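\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CPone}{\mathbb{CP}^1}
\newcommand{\sB}{\mathcal{B}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\porb}{\pi_1^{\rm orb}}
\newcommand{\eps}{\varepsilon}

\title[Fundamental groups of monotone four-orbifolds]{Fundamental groups of monotone symplectic four-orbifolds and positive K-contact five-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a closed symplectic $4$-orbifold whose symplectic form represents its first Chern class has finite orbifold fundamental group, with no restriction on the singularities. As a consequence, positive K-contact $5$-manifolds have finite fundamental group. The proof includes a bend-and-break argument for pseudo-holomorphic orbifold spheres.
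\end{abstract}

\maketitle

\section{Introduction}

It is a classical principle that a positive first Chern class forces a small fundamental group. Fano manifolds are simply connected, by the theorems of Kobayashi~\cite{Ko} and Yau. Gurjar and Zhang~\cite{GZ} proved that the smooth locus of a log del Pezzo surface has finite fundamental group. Fujiki, Kobayashi, and Lu~\cite{FKL} gave a differential-geometric proof, and Keel and McKernan~\cite{KM} obtained another one from their solution of Miyanishi's conjecture on rational curves. Braun~\cite{Br} proved finiteness for Fano orbifolds of every dimension.

These proofs use the complex structure, and the symplectic version of the principle is false in general: Reznikov's twistor spaces give counterexamples in dimension $12$~\cite{Re,FP}. In dimension $4$ it holds for manifolds, which turn out to be del Pezzo surfaces~\cite{Liu,OO}.

For $4$-orbifolds, the same classification applies to a resolution, but it only computes the fundamental group of the underlying space. The orbifold group is the group of the complement of a configuration of symplectic curves in the resolution, modulo powers of some meridians, and it depends on how this configuration is embedded.

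\subsection{Main results}
Call a symplectic orbifold $(X,\omega)$ \emph{monotone} if $c_1(X)=[\omega]$. We allow arbitrary finite isotropy groups in $U(2)$. In particular, the singular set can contain surfaces, and these can themselves be singular.

\begin{thm}\label{t:main}
The orbifold fundamental group of a closed monotone symplectic $4$-orbifold is finite.
\end{thm}

The proof rests on the following existence result.

\begin{thm}\label{t:sphere}
Let $X$ be a closed monotone symplectic $4$-orbifold with isolated singularities. For some tame almost-complex structure $J$, standard near the singular points, $X$ contains a $J$-holomorphic orbifold sphere of positive orbifold Euler characteristic.
\end{thm}

A K-contact manifold $(M,\eta,\Phi)$ is \emph{positive} if its basic first Chern class contains a basic form $\rho$ with $\rho(v,\Phi v)>0$ for all non-zero $v\in\ker\eta$. Positive Sasakian manifolds have metrics of positive Ricci curvature, so their fundamental groups are finite by Myers' theorem~\cite{BG}. In dimension $5$, the integrability assumption can be dropped.

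\begin{cor}\label{c:Kcontact}
A closed positive K-contact $5$-manifold has finite fundamental group.
\end{cor}

When $b_2=1$, monotonicity up to scale is just a sign condition, and we get the following.

\begin{cor}
If $X$ is a symplectic rational homology projective plane with $K_X\cdot[\omega]<0$, then the smooth locus of $X$ has finite fundamental group.
\end{cor}

\begin{rk}
Corollary~\ref{c:Kcontact} fails in dimension $13$, for circle bundles over Reznikov's examples. In Theorem~\ref{t:main} it is not enough to assume $c_1\cdot[\omega]>0$, as $S^2\times T^2$ shows.
\end{rk}

\subsection{History and perspectives}
Chen~\cite{Ch18} constructed symplectic resolutions of $4$-orbifolds and studied their Kodaira dimension. Li and Ning proved that complements of connected symplectic divisors of log Kodaira dimension $-\infty$ are affine-ruled~\cite{LN1}, and treated the disconnected divisors that resolve weighted projective planes~\cite{LN2}. Jo and Park~\cite{JP} determined, up to one case, the singularities of symplectic rational homology planes with rational double points. We have not found Theorem~\ref{t:main} in the literature.

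In algebraic geometry, orbifold spheres as in Theorem~\ref{t:sphere} are produced by Mori's bend-and-break~\cite{Mo}, extended to stacks by Chen and Tseng~\cite{CT}; see~\cite{LT,Xu} for recent work on Fano orbifolds and singular Fano varieties. Mori uses the Frobenius morphism to increase the degree of a curve without changing its genus. We use instead genus-$0$ covers of an orbifold sphere that are almost unramified in the orbifold sense. The idea of deforming orbifold curves off the singular points goes back to Keel and McKernan~\cite{KM}.

To pass from curves to fundamental groups, we show that a cover containing enough compact curves is compact. This is modelled on Nori's weak Lefschetz theorem~\cite{No} and on McDuff's work on spheres~\cite{Mc90}. We do not prove the symplectic analogue of the full Keel--McKernan theorem, which would give spheres avoiding the singular points.

\subsection*{Organisation of the paper}
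Section~\ref{S2} collects preliminaries on orbifolds and their curves. In Section~\ref{S3} we deduce Theorem~\ref{t:main} and Corollary~\ref{c:Kcontact} from Theorem~\ref{t:sphere}, which is proved in Section~\ref{S4}. The covers of the sphere needed there are constructed in Appendix~\ref{app}.

\subsection*{Notation and conventions}
Orbifolds are connected and effective. Throughout, $X$ is a closed monotone symplectic $4$-orbifold, $|X|$ is its underlying space, $\Gamma=\porb(X)$, and $c=c_1(X)$. We identify real homology and cohomology by Poincar\'e duality. We write $\{t\}=t-\lfloor t\rfloor$.

\section{Preliminaries on orbifolds and curves}\label{S2}

\subsection{Covers and resolutions}
Locally $X$ is a ball in $\C^2/G$, with $G\subset U(2)$ finite. Its singular set consists of finitely many points and finitely many \emph{branch curves}, which come from lines fixed by complex reflections. A branch curve $B$ has an order $m_B\ge2$, and its meridians have finite order in $\Gamma$.

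We call an almost-complex structure $J$ \emph{admissible} if it is tamed by $\omega$ and $(\omega,J)$ is K\"ahler near the singular set. Such structures exist, by the equivariant Darboux and symplectic neighbourhood theorems. Near the singular set, $|X|$ is then a normal complex surface with quotient singularities. By~\cite{Ch18}, $|X|$ is itself a symplectic orbifold $X_0$ with isolated singularities. We have $c_1(X_0)=c+\sum(1-1/m_B)B$, and $\porb(X_0)$ is the quotient of $\Gamma$ by the meridians of the branch curves.

Let $X'\to X$ be a connected orbifold cover, possibly infinite, and let $\pi\colon M\to|X'|$ be the minimal resolution. The structure $J$ lifts to $M$, and
\begin{equation}\label{e:c1}
c_1(M)=\pi^*\Big(c+\sum_B\big(1-\tfrac1{m_B}\big)B\Big)+\sum_E a_EE,\qquad a_E\ge0,
\end{equation}
where $B$ runs over the branch curves of $X'$ and $E$ over the exceptional curves. Regularising the K\"ahler potentials near the singular set~\cite{Va} and adding a small form near the exceptional curves gives a symplectic form $\Omega$ on $M$ that tames $J$. Only finitely many local models occur, so this can be done uniformly, and $(M,\Omega,J)$ has bounded geometry. In particular, connected $J$-curves of bounded area have bounded diameter.

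When $X'=X$ we write $Y$ for $M$. We can take $[\Omega]$ close to $\pi^*[\omega]$, so that $c_1(Y)\cdot[\Omega]>0$ and the following applies.

\begin{thm}[\cite{Ta,Liu,OO,LL,Mc90}]\label{t:SW}
A closed symplectic $4$-manifold $(Y,\Omega)$ with $c_1\cdot[\Omega]>0$ is rational or ruled; in particular $b^+(Y)=1$. For each tame $J$:
\begin{itemize}
\item[(i)] every point of $Y$ lies on a $J$-holomorphic sphere;
\item[(ii)] a non-zero integral class $A$ is represented by a $J$-holomorphic cycle if $A^2+c_1\cdot A\ge0$, $(A+c_1)\cdot[\Omega]>0$, and, when $Y$ is irrational ruled, $A$ pairs non-negatively with the fibre.
\end{itemize}
\end{thm}

\subsection{Spherical curves}
A \emph{curve} is a closed, irreducible, reduced $J$-holomorphic curve $C$ in $|X|$, or in $|X'|$. Since $X$ is monotone, $c\cdot C>0$. The normalisation of $C$ is naturally an orbifold, with generic stabiliser of order $m_C$, where $m_C=1$ unless $C$ is a branch curve. Let $\chi(C)$ be the Euler characteristic of the associated effective orbifold. The orbifold adjunction formula~\cite{Ch04} implies
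\begin{equation}\label{e:adj}
C^2\ge m_C\,\big(c\cdot C-\chi(C)\big).
\end{equation}
We call $C$ \emph{spherical} if $\chi(C)>0$. Its normalisation then has finite orbifold fundamental group, so all its lifts to the universal cover of $X$ are compact.

\subsection{Rational curves}\label{ss:rational}
For the rest of this section, $X$ has isolated singularities and $J$ is standard in a Darboux ball around each of them. A \emph{rational curve} is a non-constant $J$-holomorphic map $u\colon\CPone\to X$.

Near a point $y$ sent to a singular point, $u$ lifts to a multi-valued holomorphic map to $\C^2$, with monodromy $g\in G$. We say that $y$ is \emph{twisted} if $g\neq1$. In coordinates diagonalising $g$, the lift is then
\[
z\mapsto\big(z^{a}h_1(z),\,z^{a'}h_2(z)\big),\qquad 0<a,a'<1,
\]
with $h_1,h_2$ holomorphic. We call $(h_1(0),h_2(0))$ the \emph{leading coefficient}, $\alpha_y=a+a'$ the \emph{age}, and $r_y={\rm ord}(g)$ the \emph{order} of $y$. At untwisted points we set $\alpha_y=0$ and $r_y=1$. The point $y$ is \emph{heavy} if $\alpha_y>1$, and $L(u)$ is the number of heavy points. With sums over the twisted points, put
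\begin{align*}
c(u)&=c\cdot[u], & x(u)&=\sum\big(1-\tfrac1{r_y}\big)-2,\\
d(u)&=c(u)+\sum(1-\alpha_y), & \delta(u)&=d(u)+L(u)=c(u)+\sum\{-\alpha_y\}.
\end{align*}
These numbers depend only on the \emph{type} of $u$, that is, on its homology class and its monodromies. A simple rational curve is spherical exactly when $x(u)<0$.

Deformations of $u$ that preserve its type are sections of a rank-$2$ bundle $E_u$, which is spanned near a twisted point by $(z^a,0)$ and $(0,z^{a'})$. Its degree is $c(u)-\sum\alpha_y$. Hence $d(u)$ is an integer and $\delta(u)$ is a positive integer. The differential of $u$ is a homomorphism $T\CPone(-\sum y)\to E_u$, and we call $u$ \emph{immersed} if it never vanishes. At a twisted point, this means that the leading coefficient is non-zero. The quotient of $E_u$ by the line bundle spanned by the image is the \emph{normal bundle} $N_u$. We have $\deg N_u\le d(u)-2$, with equality if $u$ is immersed.

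Rescaling $z$ by $t$ multiplies the leading coefficient by $(t^a,t^{a'})$. Its class modulo rescaling and the centraliser of $g$ is the \emph{direction} of $u$ at $y$. The first variation of the direction is the value at $y$ of the normal part of the deformation.

With these bundles, the usual Fredholm theory and automatic transversality apply~\cite{CR,Ch05,HLS,IS}; see~\cite[Section~6]{CM} for generic jets when $J$ is fixed on an open set. We will use the following facts.
\begin{itemize}
\item[(F1)] If $\deg N_u\ge-1$, then $u$ is regular. A regular curve persists under small perturbations of $J$, and the nearby curves of its type form a manifold of real dimension $2(d(u)-1)$.
\item[(F2)] For generic $J$, all simple curves are regular, so they have $d\ge1$. The non-immersed ones have real codimension at least $2$, and those with a vanishing leading coefficient have codimension $4$. Given a generic finite set of points, a simple curve $B$ passes through at most $d(B)-1$ of them. The curves passing through exactly $d(B)-1$ are countably many, and they are immersed.
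\item[(F3)] Impose on an immersed curve $d-1$ conditions, each fixing a point of the image or the direction at a twisted point. The linearised problem is a Cauchy--Riemann operator on a line bundle of degree $-1$, and all such operators are invertible. So the conditions are transverse and the curve counts positively.
\end{itemize}

\subsection{Multiple covers and degenerations}

\begin{lem}\label{l:cover}
Let $v=B\circ f$, where $B$ is a rational curve and $f$ is a rational function of degree $m$ with $\beta$ critical points over untwisted points of $B$. Then
\[
x(v)\ge m\,x(B)+\beta,\qquad \delta(v)\ge m\big(\delta(B)-2\big)+2 .
\]
In particular $\delta(v)\ge\delta(B)$, and the inequality is strict if $m\ge2$ and $\delta(B)\ge3$.
\end{lem}

\begin{proof}
Let $y$ run over the preimages of the twisted points of $B$. Write $e_y$ for the ramification index, and $r$, $\alpha$ for the order and age of $f(y)$. By the Riemann--Hurwitz formula, $x(v)-m\,x(B)\ge\beta+\sum(e_y/r-1/r_y)$. Each term of the sum is non-negative, since $r_y=r/\gcd(r,e_y)$.

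Since $\alpha_y\equiv e_y\alpha \pmod 1$, we have
\[
\delta(v)=m\,d(B)+\sum\lceil e_y(\alpha-1)\rceil .
\]
A term of this sum is at least $e_y-(e_y-1)$ if $f(y)$ is heavy, and at least $-(e_y-1)$ otherwise. As $\sum(e_y-1)\le2m-2$, we get $\delta(v)\ge m\,d(B)+mL(B)-2m+2$. The last assertion follows, using $\delta(v)\ge1$ when $\delta(B)=1$.
\end{proof}

Let $u_\nu$ be rational curves of a fixed type, with their twisted points marked. After passing to a subsequence, they converge to a stable map~\cite{CR}. Call $v_1,\dots,v_n$ its non-constant components. For large $\nu$, the domain of $u_\nu$ is a union of \emph{cores} and \emph{gaps}, glued along circles in the pattern of a tree. The $i$-th core is identified with the domain of $v_i$ minus small discs around its nodes and marked points. Each gap is a planar surface mapped into a chart of $X$, and all twisted points of $u_\nu$ lie in gaps. Every twisted point of $v_i$ is the centre of one of the removed discs.

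Write $k_Q$ for the number of boundary circles of a gap $Q$. We call $Q$ \emph{trivial} if it is a disc with one marked point; it then corresponds to a marked point on some $v_i$. By stability, any other gap with $k_Q=1$ contains at least two marked points. Let $1/\eps$ be the largest order of an isotropy group of $X$.

\begin{lem}\label{l:limit}
In this situation:
\begin{itemize}
\item[(i)] $\delta(u_\nu)-1\ge\sum_i(\delta(v_i)-1)$;
\item[(ii)] $x(u_\nu)=\sum_ix(v_i)+\sum_Q\gamma(Q)$, where $\gamma(Q)=0$ if $Q$ is trivial and $\gamma(Q)\ge\eps k_Q$ otherwise.
\end{itemize}
\end{lem}

\begin{proof}
For a gap $Q$, let $y$ run over its marked points, and $y'$ over the $k_Q$ points of the $v_i$ that correspond to its boundary circles.

The monodromies at the $y$ and at the $y'$ have the same product, after conjugating the factors. Taking determinants gives $\sum\{-\alpha_y\}\equiv\sum\{-\alpha_{y'}\}\pmod1$. The left-hand side is non-negative and the right-hand side is less than $k_Q$, so
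\[
\sum\{-\alpha_y\}\ge\sum\{-\alpha_{y'}\}-(k_Q-1).
\]
Summing over $Q$ and using $\sum(k_Q-1)=n-1$ proves (i).

Additivity of the Euler characteristic gives the formula in (ii), with
\[
\gamma(Q)=k_Q-2+\sum\big(1-\tfrac1{r_y}\big)+\sum\tfrac1{r_{y'}}.
\]
This vanishes for a trivial gap. For a non-trivial gap, $k_Q-2+\sum(1-1/r_y)\ge0$, and each $1/r_{y'}$ is at least $\eps$.
\end{proof}

\section{Finiteness of the fundamental group}\label{S3}

\subsection{A compactness criterion}
For closed manifolds, the assumptions of the next lemma are usually exploited through Seiberg--Witten theory. We need the open case, so we count curves directly.

\begin{lem}\label{l:compact}
Let $(M,\Omega)$ be a connected symplectic $4$-manifold with a tame almost-complex structure of bounded geometry. If $M$ contains a closed, connected, embedded symplectic surface $H$ with $c_1(H)\ge2$ and $H^2>0$, then $M$ is compact.
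\end{lem}

\begin{proof}
Let $g$ be the genus of $H$ and $n=H^2=c_1(H)+2g-2\ge2g$. Choose a tame $J$ for which a neighbourhood of $H$ is biholomorphic to a neighbourhood of the zero section in a holomorphic line bundle $N$. We take $J$ generic elsewhere, and uniformly close to the given structure outside a compact set. On $H$, fix generic points $p_1,\dots,p_{n-2g}$ and generic loops $\gamma_1,\dots,\gamma_{2g}$ forming a standard basis of $H_1(H)$.

For $z\notin H$, let $\sM_z$ be the set of connected embedded $J$-curves homologous to $H$ that pass through $z$ and cut out on $H$ a divisor
\begin{equation}\label{e:divisor}
p_1+\dots+p_{n-2g}+t_1+\dots+t_{2g},\qquad t_i\in\gamma_i.
\end{equation}
Write $I(A)=A^2+c_1(A)$. We have imposed $2n+2-2g=I(H)$ real conditions, and $I(H)$ is the dimension of the space of embedded curves. We claim that $\sM_z$ has odd cardinality for generic $z$. This suffices: a dense set of points then lies on connected curves of area $\Omega(H)$ that meet $H$, so $M$ is bounded.

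First let $z$ tend to a generic point $z_0\in H$. A limit of curves in $\sM_z$ that did not contain $H$ would cut out a divisor of the form~\eqref{e:divisor} containing $z_0$, which is impossible. So the limit contains $H$, and it equals $H$ by comparing areas. Hence, for $z$ close to $z_0$, the elements of $\sM_z$ are holomorphic sections of $N$. They are regular, as $H^1(N)=0$, and there is exactly one for each divisor~\eqref{e:divisor} in the linear system $|N|$. The Abel--Jacobi map $\gamma_1\times\dots\times\gamma_{2g}\to{\rm Jac}(H)$ is an isomorphism on $H_1$, so it has degree $\pm1$. Thus $\sM_z$ has odd cardinality.

Now move $z$ along a generic path in $M\setminus H$. We check compactness by Taubes' index count~\cite{Ta}. The curves stay in a compact set, and a limit is a connected cycle $\sum m_iB_i$. It passes through a point outside $H$, so by comparing areas it does not contain $H$. Its support satisfies all the incidence conditions. By genericity $\sum I(B_i)\ge I(H)-1$, and so $\sum I(B_i)\ge I(H)$, since these numbers are even. On the other hand,
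\[
I(H)=\sum m_i\big(H\cdot B_i+c_1(B_i)\big).
\]
By genericity again $I(B_i)\ge0$, and either $B_i^2\ge0$ or $B_i$ is an exceptional sphere. For an exceptional sphere, the $i$-th term is at least $1$, while $I(B_i)=0$. If $B_i^2\ge0$, it is at least
\[
m_i\Big(I(B_i)+(m_i-1)B_i^2+\sum_{j\ne i}B_i\cdot B_j\Big),
\]
which exceeds $I(B_i)$ unless the cycle is $B_i$ itself. So the limit is reduced and irreducible. Singular points and collisions of the $t_i$ have codimension $2$, and do not occur along the path. The parity of $\sM_z$ is therefore constant.
\end{proof}

\begin{prop}\label{p:criterion}
Let $X'\to X$ be a connected orbifold cover and $\Lambda$ a group of deck transformations. Let $P\neq0$ be a $\Lambda$-invariant combination, with positive coefficients, of compact curves in $X'$ forming finitely many $\Lambda$-orbits. If $P\cdot Z>0$ for each component $Z$ of $P$, then $X'$ is compact.
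\end{prop}

\begin{proof}
Let $\hat P=\pi^*P$ be the pull-back to the resolution $M$, and let $\sK$ be the set of its components. This is a locally finite family of compact curves, with finitely many orbits and finite stabilisers. For $Z\in\sK$ we have $\hat P\cdot Z\ge0$, with equality exactly when $Z$ is exceptional for $\pi$.

For an invariant class $\beta$ and an invariant divisor $D=\sum p_ZZ$ supported on $\sK$, put
\[
\langle\beta,D\rangle=\sum_{Z\in\sK/\Lambda}p_Z\,(\beta\cdot Z)/|\Lambda_Z|.
\]
This pairing is symmetric on invariant divisors supported on $\sK$. We claim that $\langle c_1(M),\hat P\rangle>0$. Indeed, in~\eqref{e:c1} the class $c$ contributes positively and the exceptional curves contribute $0$. The branch curves contribute non-negatively: by assumption if they are components of $P$, and by positivity of intersections if they are not.

We now blow down equivariantly. Any finite subfamily of $\sK$ can be perturbed and smoothed into connected embedded symplectic surfaces that meet positively and transversely~\cite{Mc91}. This remains true after blowing down an exceptional sphere of the family.

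Since $\langle c_1,\hat P\rangle>0$, some member $Z$ has $c_1(Z)\ge1$. If $Z^2\ge0$, we stop and put $F=Z$. Otherwise $Z$ is an exceptional sphere, by adjunction. If it meets a translate $Z'\neq Z$, we stop and let $F$ be the smoothing of $Z\cup Z'$. In the remaining case we blow down the whole orbit of $Z$ and push $\hat P$ forward. The new divisor pulls back to $\hat P+\sum(\hat P\cdot Z')Z'$, where $Z'$ runs over the orbit. So it is still non-negative on all members, and its pairing with $c_1$ has not decreased. We then repeat.

The number of orbits drops at each step, so the process stops. It produces $F$ with $c_1(F)\ge1$ and $F^2\ge0$, which is non-negative on all surviving members. The process is purely numerical, and any finite part of its outcome depends on finitely many members of $\sK$. So it is realised by symplectic surfaces in a manifold $M'$ obtained from $M$ by finitely many blow-downs.

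If $F^2>0$, let $H$ be the smoothing of two positively intersecting copies of $F$. Suppose that $F^2=0$. Then some surviving member $W$ has $F\cdot W>0$. Otherwise the total transform $\hat F$, a non-zero effective combination of members of $\sK$, would be orthogonal to all of $\sK$, hence to $\hat P$. It would then be supported on the exceptional curves of $\pi$, which span a negative definite lattice, contradicting $\hat F^2=0$. Let $H$ be the smoothing of $W$ together with many parallel copies of $F$.

In both cases $c_1(H)\ge2$ and $H^2>0$. By Lemma~\ref{l:compact}, $M'$ is compact, and so is $X'$.
\end{proof}

\begin{cor}\label{c:enough}
If $c$ is a positive combination of spherical curves, then $\Gamma$ is finite.
\end{cor}

\begin{proof}
Apply Proposition~\ref{p:criterion} to the pull-back of this combination to the universal cover, with $\Lambda=\Gamma$.
\end{proof}

\subsection{The case $b_2\ge2$}
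The argument here follows the proof of the rationality theorem in Mori theory.

\begin{prop}\label{p:rank2}
If $b_2(X)\ge2$, then for each admissible $J$ the class $c$ is a positive combination of spherical curves.
\end{prop}

\begin{proof}
By Theorem~\ref{t:SW}, the intersection form of $X$ is Lorentzian. Let $\mathcal V$ be its closed forward cone, which contains $c$ in its interior. Let $\mathcal N$ be the convex cone spanned by the curves with $C^2\le0$; these are spherical, by~\eqref{e:adj}. It suffices to show that the dual cone $\mathcal N^*$ is contained in $\mathcal V$. For then the closure of $\mathcal N$ contains $\mathcal V^*=\mathcal V$, and so $\mathcal N$ contains the interior point $c$.

Suppose not. As $b_2\ge2$, we can find $\xi\in\mathcal N^*\setminus\mathcal V$ that is not proportional to $c$. The open segment from $c$ to $\xi$ meets $\partial\mathcal V$ in a class $P\neq0$. This class is positive on the curves with $C^2\le0$ by construction, and on the others by the light cone lemma. So $P$ is positive on all curves, and $P^2=0$.

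Fix $0<\theta<c\cdot P/2$, and consider the lattice of classes in $H_2(X;\mathbb Q)$ whose pull-back to $Y$ is integral. We claim that it contains classes
\[
A=kP+v,\qquad k\to\infty,\qquad v \text{ bounded},\qquad -\theta<P\cdot v\le0 .
\]
If the ray of $P$ is rational, take $v=0$. Otherwise let $U$ be the smallest rational subspace containing $P$. The class $P$ is not orthogonal to $U$, for then $\R P$ would be the radical of $U$, which is rational. The claim now follows from Kronecker's theorem applied in $U$.

We have $A^2\ge-2k\theta-O(1)$. By~\eqref{e:c1}, $c_1(Y)\cdot\pi^*A\ge k\,c\cdot P-O(1)$. If $Y$ is irrational ruled, then $\pi^*A$ is non-negative on the fibre for large $k$: either $\pi^*P$ is positive on the fibre, or it is proportional to it and $v=0$. So Theorem~\ref{t:SW}(ii) applies to $\pi^*A$, and $A$ is a non-zero sum of curves. Hence $P\cdot A>0$, whereas $P\cdot A=P\cdot v\le0$.
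\end{proof}

\subsection{Branch curves and the proof of Theorem~\ref{t:main}}

\begin{prop}\label{p:nori}
The meridians of a non-spherical branch curve generate a finite normal subgroup of $\Gamma$.
\end{prop}

\begin{proof}
Let $\Gamma'\subset\Gamma$ be the image of the orbifold fundamental group of the normalisation of the branch curve $B$. The meridian $\mu$ generates the generic stabiliser, which acts on the normal bundle by scalars. So $\mu$ is a central element of $\Gamma'$.

In the cover $X'$ associated to $\Gamma'$, the curve $B$ lifts to a compact curve $B'$ with the same normalisation. Since $\chi(B')\le0$, the inequality~\eqref{e:adj} gives $(B')^2>0$. Proposition~\ref{p:criterion}, with $P=B'$ and $\Lambda$ trivial, shows that $X'$ is compact.

Thus $\Gamma'$ has finite index, and $\mu$ has finitely many conjugates. A finite conjugation-invariant set of elements of finite order generates a finite subgroup, by Dicman's lemma~\cite[14.5.7]{Ro}.
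\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}, assuming Theorem~\ref{t:sphere}]
If $b_2(X)\ge2$, combine Proposition~\ref{p:rank2} and Corollary~\ref{c:enough}. Suppose that $b_2(X)=1$, so that every curve is a positive multiple of $c$. If some branch curve is spherical, Corollary~\ref{c:enough} applies again.

Otherwise, by Proposition~\ref{p:nori}, the kernel of $\Gamma\to\porb(X_0)$ is finite. The orbifold $X_0$ has isolated singularities and $b_2=1$, and $c_1(X_0)$ is a positive multiple of $c$. So $X_0$ is monotone, after rescaling. It contains a spherical curve by Theorem~\ref{t:sphere}, and $\porb(X_0)$ is finite by Corollary~\ref{c:enough}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:Kcontact}]
The closure of the Reeb flow is a torus $T$ that preserves $\eta$ and $\Phi$. The form $\rho$ is the Chern form of a $T$-invariant connection on $\det(\ker\eta,\Phi)$ for which the natural lift of the Reeb field $\xi$ is horizontal.

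Choose $\xi'\in{\rm Lie}(T)$ close to $\xi$ and generating a circle, and put $\eta'=\eta/\eta(\xi')$. The vertical part of the natural lift of $\xi'$ is a small invariant function. Correcting the connection by this function times $\eta'$ makes the lift horizontal. The new Chern form $\rho'$ is basic for $\xi'$ and close to $\rho$, so it still tames $\Phi$. It descends to a monotone symplectic form on the orbifold $X=M/S^1$.

By Theorem~\ref{t:main}, $\porb(X)$ is finite. The kernel of $\pi_1(M)\to\porb(X)$ is generated by a generic orbit. The corresponding finite cover of $M$ has cyclic fundamental group and is a Seifert bundle with non-zero real Euler class $[d\eta']$. So the orbit is torsion in its first homology, and the kernel is finite.
\end{proof}

\section{Existence of spherical curves}\label{S4}

In this section we prove Theorem~\ref{t:sphere}, in the setting of Section~\ref{ss:rational}. We argue by contradiction, and assume throughout that there is no spherical curve for any $J$. Every simple rational curve then has $x\ge0$, and so at least three twisted points.

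Let $\sC$ be the set of simple rational curves with $L\le2$ that are holomorphic and regular for some $J$. We will show that breaking a curve of $\sC$ lowers the ratio $x/c$ by a definite amount, while suitable covers almost preserve it.

\begin{lem}
The set $\sC$ is non-empty.
\end{lem}

\begin{proof}
Take $J$ generic. By Theorem~\ref{t:SW}(i), there is a simple $J$-sphere through a generic point of $Y$. A generic nearby sphere meets the exceptional curves transversely, away from their intersections. We show that its image in $X$ has no heavy points.

Near an intersection point with $E$, choose coordinates $(t,s)$ on $Y$ with $E=\{t=0\}$. The map $\pi$ lifts to $(t^ah_1(t,s),t^{a'}h_2(t,s))$, whose Jacobian vanishes along $E$ to order at least $a+a'-1$. By~\eqref{e:c1} this order is $-a_E\le0$. So $a+a'\le1$.
\end{proof}

\subsection{Breaking curves}

\begin{prop}\label{p:break}
Let $u\in\sC$ with $d(u)\ge7$. Then there are $B_1,\dots,B_n\in\sC$ and positive integers $m_i$ such that
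\begin{gather*}
c(u)=\sum m_i\,c(B_i),\qquad x(u)\ge\sum m_i\,x(B_i)+\eps n,\\
\sum\big(d(B_i)-1\big)\ge d(u)-2 .
\end{gather*}
\end{prop}

\begin{proof}
Write $d=d(u)$. By (F1) we can assume that $J$ is generic. Label the twisted points, and choose two of them, $p$ and $q$, which include all the heavy ones. Let $\sB$ be the space of simple curves of the type of $u$ with $d-2$ further marked points mapped to fixed generic points of $X$. This is an oriented surface.

\smallskip\noindent\emph{A function on $\sB$.}
Choose the coordinate on the domain so that $p=0$ and $q=\infty$. Let $\ell_p$ be a weighted homogeneous polynomial in the leading coefficient at $p$ that is invariant under the centraliser of the monodromy. We take it to vanish on finitely many generic directions, one of which we are free to prescribe. Choose $\ell_q$ in the same way. After taking powers, the two polynomials have the same weight. Rescaling the coordinate then multiplies them by inverse factors, so
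\[
\varphi=\ell_p\,\ell_q\colon\sB\to\C
\]
is well defined.

By (F3), the position of $d-2$ marked points and the direction at $p$ give local coordinates on the moduli space near an immersed curve. So we can choose the generic points, and then $\ell_p$, in such a way that $\varphi$ has a zero. By (F2) and (F3), all zeros of $\varphi$ are isolated and have positive index.

\smallskip\noindent\emph{Limits.}
Let $u_\nu$ be a divergent sequence in $\sB$. By (F2), moving each $u_\nu$ slightly, we can assume that they are immersed. Pass to a stable limit, with non-constant components $v_i=B_i\circ f_i$, where $B_i$ is simple and $\deg f_i=m_i$. The limit passes through the generic points, so
\begin{equation}\label{e:points}
\sum\big(d(B_i)-1\big)\ge d-2 .
\end{equation}

Some gap is non-trivial. Otherwise the limit is a single component of the type of $u$. It is not simple, since the sequence diverges. Lemma~\ref{l:cover} and~\eqref{e:points} then give $d+2\ge\delta(u)\ge2(d-3)+2$, which is false for $d\ge7$. It follows that each core is adjacent to a non-trivial gap.

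By Lemmas~\ref{l:cover} and~\ref{l:limit}(i),
\begin{equation}\label{e:count}
\sum\big(d(B_i)-1+L(B_i)\big)\le\sum\big(\delta(v_i)-1\big)\le\delta(u)-1\le d+1 .
\end{equation}
Comparing with~\eqref{e:points} gives $\sum L(B_i)\le3$.

If $L(B_i)\le2$ for all $i$, then all $B_i$ are in $\sC$. The proposition follows from Lemmas~\ref{l:cover} and~\ref{l:limit}(ii) and from~\eqref{e:points}.

Otherwise, say, $L(B_1)=3$ and $L(B_i)=0$ for $i>1$, and equality holds throughout~\eqref{e:points} and~\eqref{e:count}. Then $B_1$ is different from the other $B_i$, and $m_1=1$ by Lemma~\ref{l:cover}. Moreover $B_1$ passes through exactly $d(B_1)-1$ of the generic points. So it is immersed and belongs to a countable set that does not depend on $\ell_p$ and $\ell_q$. There are two cases.

\smallskip\noindent\emph{Case 1: $p$ and $q$ are not both marked points of $v_1$.}
The complement of the first core in the domain of $u_\nu$ is a union of discs. Call \emph{discarded} those discs, one or two in number, that contain $p$ or $q$ and are not trivial gaps. We define a map $w$ by keeping $u_\nu$ outside the discarded discs, and replacing it on each of them by the corresponding small disc of $B_1$.

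We interpolate on thin annuli, where $u_\nu$ is $C^1$-close to $B_1$. They can be chosen so that $B_1$ embeds them away from the singular points and from the rest of the limit. For large $\nu$, the map $w$ is then simple and immersed, and it is holomorphic for a tame structure that differs from $J$ only near the annuli.

All twisted points of $u_\nu$ other than $p$ and $q$ have age at most $1$, so $L(w)\le2$. The proof of Lemma~\ref{l:limit}(i) applies to $w$, with the cores and gaps that it retains. Since $L(B_1)=3$, it gives
\[
d(w)-1\ \ge\ \delta(w)-3\ \ge\ 1+\sum_{\text{retained}}\big(d(B_i)-1\big).
\]
In particular $w$ is regular by (F1), and $w\in\sC$. Subtracting the formula of Lemma~\ref{l:limit}(ii) for $w$ from the one for $u_\nu$, we obtain
\[
x(u)=x(w)+\sum_{\text{discarded}}x(v_i)+\sum_{\text{discarded}}\gamma(Q).
\]
The first core and each discarded core are adjacent to a non-trivial discarded gap. Hence $w$ and the discarded $B_i$ satisfy the conclusion of the proposition.

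\smallskip\noindent\emph{Case 2: $p$ and $q$ are both marked points of $v_1$.}
Then $\varphi(u_\nu)$ converges to the value of $\ell_p\ell_q$ on $B_1$. There are countably many such values. None of them is $0$, because the zeros of $\ell_p$ and $\ell_q$ are generic.

\smallskip\noindent\emph{Conclusion.}
If the proposition fails for $u$, every divergent sequence has a subsequence as in Case~2. Then $\varphi$ is bounded, and its limit values at infinity form a countable compact set $S$ with $0\notin S$. The set $\C\setminus S$ is connected and $\varphi$ is proper over it, so $\varphi$ has a well-defined degree there. This degree is zero because $\varphi$ is bounded, and positive by counting zeros. This is a contradiction.
\end{proof}

\subsection{Deforming covers}

\begin{prop}\label{p:covers}
Let $C\in\sC$. For arbitrarily large $n$, there is $w\in\sC$ with
\[
c(w)=n\,c(C),\qquad x(w)\le n\,x(C)+2,\qquad d(w)\ge n\,c(C)-2 .
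\]
\end{prop}

\begin{proof}
Apply Lemma~\ref{l:hurwitz} to the twisted points of $C$ and their orders, with $I$ the set of heavy points. We get a rational function $f$ of large degree $n$, with two distinguished points. Put $v=C\circ f$. Apart from the two distinguished points, the twisted points of $v$ are unramified preimages of points that are not heavy. So $L(v)\le2$, $d(v)\ge n\,c(C)-2$, and $x(v)\le W(f)\le n\,x(C)+2$. It suffices to find a simple regular curve of the type of $v$. We can assume that $d(v)\ge9$.

After a generic perturbation, $C$ is immersed away from the singular points of $X$, with transverse double points. We can then change $J$, keeping $C$ holomorphic, so that it is integrable near the image of $C$. This is the usual construction: make $J$ standard near the double points, and use a holomorphic line bundle as a model for a neighbourhood of the rest of the curve.

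The curves close to $v$ and of the same type now form a complex space, whose components have dimension at least the index $d(v)-1$. Fix a component through $v$, and write its general member as $w=B\circ f'$, with $B$ simple and $\deg f'=m$.

As $w$ tends to $v$, the curves $B$ converge to a stable map whose non-constant components cover $C$ with total degree $n/m$. By Lemmas~\ref{l:cover} and~\ref{l:limit}(ii), $m\,x(B)\ge n\,x(C)$. By Lemma~\ref{l:cover} again, $f'$ has at most
\[
x(v)-m\,x(B)\le2
\]
critical points over untwisted points of $B$. Their critical values determine $f'$ up to finitely many choices. So the curves $B$ move in a family of dimension at least $d(v)-3$.

At a general point of a family of distinct simple curves, the tangent space injects into $H^0(N_B)$, as in~\cite{AC}. Hence
\[
d(B)-2\ge\deg N_B\ge d(v)-4 .
\]
If $m\ge2$, Lemma~\ref{l:cover} gives $d(v)+2\ge\delta(w)\ge2(d(v)-4)+2$, which is false for $d(v)\ge9$. So $w$ is simple and $\deg N_w\ge0$. By (F1), $w$ is regular.
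\end{proof}

\subsection{The proof of Theorem~\ref{t:sphere}}
On $\sC$, the functions $c>0$ and $x\ge0$ take values in $\frac1N\Z$ for a fixed $N$. Each curve $B_i$ given by Proposition~\ref{p:break} has either smaller $c$ than $u$, or the same $c$ and smaller $x$. So we can argue by induction on $(c,x)$. In particular, $\sC$ contains curves with $d\le6$.

Such curves have $c\le d+L\le8$, so the ratio $x/c$ attains a minimum $\lambda$ on them, at a curve $C$. Put $\Psi=x-\lambda c$. We claim that
\begin{equation}\label{e:psi}
\Psi(u)\ge\frac\eps7\max\{0,\,d(u)-6\}\qquad\text{for all }u\in\sC .
\end{equation}
For $d(u)\le6$ this is the definition of $\lambda$. For $d(u)\ge7$, Proposition~\ref{p:break} and the inductive hypothesis give
\[
\Psi(u)\ge\sum\Psi(B_i)+\eps n\ge\frac\eps7\sum\big(d(B_i)+1\big)\ge\frac\eps7\big(d(u)-2\big).
\]

Now apply Proposition~\ref{p:covers} to $C$. Since $\Psi(C)=0$, it gives curves $w\in\sC$ with $\Psi(w)\le2$ and $d(w)$ arbitrarily large. This contradicts~\eqref{e:psi}. \qed

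\appendix
\section{Almost unramified covers of orbifold spheres}\label{app}

Fix distinct points $a_1,\dots,a_h\in\CPone$ and integers $r_j\ge2$ such that $x=\sum(1-1/r_j)-2\ge0$. Fix also a set $I\subset\{1,\dots,h\}$ with at most two elements.

A rational function $f$ with two distinguished points $p\neq q$, its \emph{ends}, is \emph{allowed} if every other point over each $a_j$ satisfies one of two conditions: its ramification index is divisible by $r_j$, or it is unramified and $j\notin I$. Let $W(f)$ be the sum of the weights $1-1/r_j$ over the points of the second kind.

\begin{lem}\label{l:hurwitz}
There are allowed functions $f$ of arbitrarily large degree with $W(f)\le x\deg f+2$.
\end{lem}

\begin{proof}
Write $r_p=r_j$ if $f(p)=a_j$, and $r_p=1$ if $f(p)$ is none of the $a_j$; similarly for $q$. Let $e_p$ and $e_q$ be the ramification indices at the ends. By factoring cycles in the monodromy, we can put an allowed function in the following \emph{normal form}, without changing its degree or $W$:
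\begin{itemize}
\item the points of the first kind over $a_j$ have index exactly $r_j$;
\item $e_p\le r_p$ and $e_q\le r_q$;
\item the remaining critical points are simple, and their critical values are distinct from each other, from the $a_j$, and from $f(p)$ and $f(q)$.
\end{itemize}
Let $\beta$ be the number of these remaining critical points. The Riemann--Hurwitz formula reads
\begin{equation}\label{e:RH}
W(f)=x\deg f+\beta+\frac{e_p}{r_p}+\frac{e_q}{r_q}.
\end{equation}
So it suffices to find functions in normal form with $\beta=0$ and arbitrarily large degree.

\smallskip\noindent\emph{Step 1: if $\beta\ge1$, there are allowed $f_1$, $f_2$ with $\deg f=\deg f_1+\deg f_2$ and $W(f)=W(f_1)+W(f_2)$.}
Move one simple critical value $t$, keeping the other critical values, $f(p)$, and $f(q)$ fixed. The resulting functions form a finite cover $\mathcal H$ of a punctured sphere. Choose coordinates in which the ends and their images are finite, and write $f(z)-f(p)=u_p(z-p)^{e_p}+\cdots$, and similarly at $q$. The quantity
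\[
\varphi=u_p^{e_q}\,u_q^{e_p}\,(p-q)^{2e_pe_q}
\]
does not depend on the coordinate $z$, and defines a holomorphic function on $\mathcal H$.

This function is not constant. To see this, change the coordinate so that $p=0$ and $q=\infty$, and let $\zeta$ be the moving critical point. Then $\partial_tf/f'$ is a vector field that vanishes at $0$ and $\infty$, and whose only pole is a simple one at $\zeta$. So
\[
\partial_tf=\Big(\frac{\kappa z}{z-\zeta}+\kappa'z\Big)f',\qquad\kappa\ne0,
\]
and comparing leading coefficients at $0$ and $\infty$ gives $\partial_t\log\varphi=-e_pe_q\kappa/\zeta\neq0$.

Hence $\varphi$ is unbounded near some puncture of $\mathcal H$. There $t$ collides with one of the fixed values, and the monodromy at that value is multiplied by a transposition. If the transposition joins two cycles, the functions converge to a rational function of the same degree, and $\varphi$ is bounded. So it cuts a cycle in two. By the Riemann--Hurwitz formula, the limit then consists of two rational functions $f_1$, $f_2$, each with one new point coming from that cycle.

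If the cycle corresponds to neither end and both ends lie on the same component, then the functions converge uniformly near the ends, and $\varphi$ is again bounded. In all other cases, each component contains at most two points among the old ends and the new points. Take these as its ends, adding a generic point if necessary. The two functions are allowed, and $W$ is additive because the cycle that was cut has length at least $2$.

\smallskip\noindent\emph{Step 2.}
The identity is allowed, if its ends include the $a_j$ with $j\in I$. Suppose that the functions in normal form with $\beta=0$ have bounded degree. Then one of them, $f$, minimises $W/\deg$. By Step~1 and induction on the degree, $f$ minimises this ratio among all allowed functions. By~\eqref{e:RH}, $W(f)>0$.

Put $p=0$, $q=\infty$, and $R=r_1\cdots r_h$. The function $f(z^R)$ is allowed and has the same ratio as $f$. Its ramification indices at $0$ and $\infty$ are divisible by every $r_j$, so these two points no longer need to be ends. Choosing instead two points of the second kind as ends lowers $W$. This contradicts the minimality of $f$.
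\end{proof}

\end{document}
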